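\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\I}{\mathbf I}
\newcommand{\J}{\mathbf J}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Tab}{\operatorname{Tab}}
\newcommand{\cmp}{\operatorname{cmp}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{\bf\Large Tur\'an densities of single hypergraphs can be prescribed throughout $[r!/r^r,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liu and Pikhurko proved that Tur\'an densities of finite families of $r$-graphs have unbounded algebraic degree. For every sufficiently large $r$, we determine which algebraic numbers are Tur\'an densities of a single $r$-graph: they are $0$ and all algebraic numbers in $[r!/r^r,1)$. More generally, we show that the same answer holds for all real numbers that can be computed to $n$ binary places in time $2^{o(n)}$.
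\end{abstract}

\section{Introduction}

Let $r\ge2$. An \emph{$r$-graph} is a family of $r$-element subsets, called edges, of a vertex set. For a family $\mathcal F$ of $r$-graphs, let $\mathrm{ex}(n,\mathcal F)$ be the largest size of an $n$-vertex $r$-graph with no subgraph in $\mathcal F$. The limit $\pi(\mathcal F):=\lim_{n\to\infty}\mathrm{ex}(n,\mathcal F)/\binom nr$ is the \emph{Tur\'an density} of $\mathcal F$; see the survey~\cite{Kee}. We write
\[
\Pi^{(r)}_1\subseteq\Pi^{(r)}_{\rm fin}\subseteq\Pi^{(r)}_\infty
\]
for the sets of Tur\'an densities of single finite $r$-graphs, of finite families and of arbitrary families. Erd\H os~\cite{Erd} showed that none of these sets meets $(0,r!/r^r)$. Since one forbidden $r$-graph always gives density less than $1$, we have
\begin{equation}\label{eq:erdos}
\Pi^{(r)}_1\subseteq\{0\}\cup[r!/r^r,1).
\end{equation}

One line of research asks where these densities lie. Frankl and R\"odl~\cite{FR} found the first non-jumps, and Liu and Pikhurko~\cite{LP2} showed that $\Pi^{(r)}_\infty$ contains an interval ending at $1$ for every $r\ge3$. Using a construction of Gu, Gillott and Randall Shaw~\cite{GRS} obtained an interval of non-jumps from $\frac92r!/r^r$ up to an absolute constant, for large $r$. Chen and Liu (see~\cite[Section~1]{XY}) proved that $\Pi^{(r)}_1$ is dense in $[r!/r^r,1]$ for large $r$.

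A second line concerns the arithmetic of the densities. Irrational elements of $\Pi^{(r)}_{\rm fin}$ were found by Baber and Talbot~\cite{BT12} and by Pikhurko~\cite{Pik}. Answering a question of Grosu~\cite{Gro}, Liu and Pikhurko~\cite{LP1} proved that $\Pi^{(r)}_{\rm fin}$ contains algebraic numbers of arbitrarily large degree for every $r\ge3$. Ai, Ding, Liu and Yang~\cite{ADLY} extended this to $\Pi^{(r)}_1$. Xiao and Yang~\cite{XY} then showed that every real number field is generated by elements of $\Pi^{(r)}_1$ arbitrarily close to $1$. For large $r$, Li, Liu and Liu (see~\cite[Appendix~B]{LL}) found transcendental elements of $\Pi^{(r)}_{\rm fin}$, and Li and Liu~\cite{LL} encoded Turing machines in Tur\'an problems.

These results prescribe the approximate position of a density, or its degree, or its field. It is natural to try to prescribe the number itself.

\begin{problem}\label{prob}
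Given $r$, which real algebraic numbers belong to $\Pi^{(r)}_1$?
\end{problem}

We solve this problem for all large $r$, and our answer also covers many transcendental numbers. Call a real number $\alpha$ \emph{fast} if some Turing machine, given $n$, finds in time $2^{o(n)}$ an integer $a$ with $|\alpha-a2^{-n}|\le2^{-n}$. All real algebraic numbers are fast, and so are $1/e$, $\pi/4$ and $\ln2$.

\begin{theorem}\label{thm:main}
There is an integer $r_0$ such that, for every $r\ge r_0$ and every fast real number $\alpha$,
\[
\alpha\in\Pi^{(r)}_1\quad\Longleftrightarrow\quad\alpha\in\{0\}\cup[r!/r^r,1).
\]
In particular, for $r\ge r_0$, every algebraic number in $[r!/r^r,1)$ is the Tur\'an density of a single $r$-graph.
\end{theorem}

Here $r_0$ does not depend on $\alpha$. By Erd\H os's theorem, no further algebraic number below $1$ arises even if infinite families are allowed. For large $r$, Theorem~\ref{thm:main} contains the theorem of Liu and Pikhurko, its refinements for $\Pi^{(r)}_1$ quoted above, and the theorem of Chen and Liu. Some lower bound on $r$ is necessary: by a result of Baber and Talbot~\cite{BT11}, a subinterval of $(2/9,1)$ contains no Tur\'an density of $3$-graphs.

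\section{Preliminaries}

A \emph{weighting} of an $r$-graph $G$ is an assignment $x$ of non-negative reals to its vertices. Its \emph{value} is $P_G(x):=\sum_{e\in G}\prod_{v\in e}x_v$. We use two normalizations of the Lagrangian:
\[
\lambda(G):=r!\sup\Big\{P_G(x):\sum_v x_v=1\Big\},\qquad
\kappa(G):=\sup\Big\{P_G(x):\sum_v x_v=r\Big\}.
\]
Thus $\lambda(G)=\theta_r\kappa(G)$, where $\theta_r:=r!/r^r$, and a single edge has $\kappa=1$. Some of our constructions are countably infinite. Their Lagrangian is the supremum over their finite subgraphs.

We write $H\to G$ if there is a \emph{homomorphism}, that is, a vertex map taking each edge of $H$ onto an edge of $G$. This implies $\lambda(H)\le\lambda(G)$. A pair of vertices is \emph{covered} if it lies in an edge, and homomorphisms are injective on pairwise covered sets.

A finite $r$-graph with an edge is \emph{dense} if deleting any vertex lowers its Lagrangian. Every finite $r$-graph with an edge has a dense induced subgraph with the same Lagrangian, and in a dense $r$-graph all pairs are covered~\cite{FR}. An optimal weighting $x$ of total weight $1$ satisfies $x_v\le1/r$, because $rx_vP_G(x)=x_v\partial_vP_G(x)\le P_G(x)$.

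The standard formula $\pi(F)=\sup\{\lambda(H):F\not\to H\}$ (see~\cite[Sections~2 and~3]{Kee}) gives the following.

\begin{lemma}\label{lem:turan}
Let $F$ be a finite $r$-graph. If $F\not\to G$ and $F\to H$ for every dense $H$ with $\lambda(H)>\lambda(G)$, then $\pi(F)=\lambda(G)$.
\end{lemma}

If $G$ and $G'$ have disjoint vertex sets, let $G*G':=\{e\cup e':e\in G,\ e'\in G'\}$. The weighted AM-GM inequality gives (cf.~\cite[Lemma~7]{GRS})
\begin{equation}\label{eq:join}
\kappa(G*G')=\kappa(G)\kappa(G').
\end{equation}

The \emph{product} $H_1\times\dots\times H_n$ of $r$-graphs has vertex set $\prod_i V(H_i)$. An $r$-set is an edge if each of its projections is an edge. The product has a homomorphism to each factor. It has been used to replace a forbidden family by one hypergraph, for example in~\cite{XY}. We will analyse it with the following theorem of Greenwell and Lov\'asz~\cite{GL}; see also~\cite{ADFS}.

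\begin{theorem}[\cite{GL}]\label{thm:GL}
Let $m\ge3$, and join two elements of $[m]^n$ if they differ in every coordinate. An independent set in this graph has at most $m^{n-1}$ elements, with equality only for the sets $\{v:v_i=a\}$.
\end{theorem}

Note that disjoint sets of this last form use the same coordinate $i$.

\begin{lemma}\label{lem:fast}
The fast numbers form a real closed field. Consequently, the following holds. Let $\varphi(\tau)$ be the maximum of a rational polynomial in $(x,\tau)$ over $x$ in a rational simplex, and let $\tau_0<\tau_1$ be rational. If $\alpha$ is fast and $\varphi(\tau_0)\le\alpha\le\varphi(\tau_1)$, then $\varphi(\tau)=\alpha$ for some fast $\tau\in[\tau_0,\tau_1]$.
\end{lemma}
\begin{proof}
Closure under the field operations is clear. A real number algebraic over this field is a simple root of a polynomial with fast coefficients. Bisection in a fixed small interval finds it to $n$ places from $n+O(1)$ places of the coefficients, in polynomial additional time. For the last statement, a real solution $\tau$ exists by continuity. By the Tarski--Seidenberg transfer principle~\cite[Chapter~5]{BCR}, there is one in every real closed subfield containing $\alpha$.
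\end{proof}

The same principle shows that the Lagrangian of a finite hypergraph is algebraic.

\section{Proof of Theorem~\ref{thm:main}}

A single edge has Tur\'an density $0$. So, by~\eqref{eq:erdos}, we have to realize each fast $\alpha\in[\theta_r,1)$.

In Section~\ref{sec:engine} we build a structure of fixed uniformity whose optimal value is any given fast number in a short interval. The upper bound on this value follows from conditions on boundedly many vertices at a time. Section~\ref{sec:frames} explains how to turn such a structure into one forbidden hypergraph. The remaining subsections move the short interval across the whole range.

\subsection{A structure with a prescribed value}\label{sec:engine}

A \emph{structure} $\J$ is a vertex set carrying $s$-graphs $R_0,\dots,R_p$. A homomorphism of structures must be a homomorphism for each $R_i$. We say that $\J$ is \emph{$N$-locally} $\I$ if $\J$ is finite and each of its substructures on at most $N$ vertices has a homomorphism to $\I$.

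Let $V_1,\dots,V_s$ be disjoint sets, called \emph{parts}. Fix $i\ne j$. For every transversal $w$ of the other $s-2$ parts, choose a partition of $V_i\cup V_j$ into two sides. The $s$-graph of all sets $w\cup\{u,v\}$ with $u,v$ on opposite sides is called a \emph{test on $i,j$}. A structure on $V_1\cup\dots\cup V_s$ is \emph{standard} if $R_0$ consists of transversals of the parts and $R_1,\dots,R_p$ are tests.

\begin{proposition}\label{prop:engine}
There are positive integers $s,p,K$ and rationals $0<\tau_0<\tau_1<1$ such that, for every fast $\tau\in[\tau_0,\tau_1]$, there are a standard structure $\I$ and an integer $N$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Some weighting of $\I$ of total weight $s$ gives value $\tau$ to $R_0$ and value $1$ to every test.
\item Let $\J$ be $N$-locally $\I$, and let $f_i$ be the value of $R_i$ under a weighting $\xi$ of $\J$ of total weight $s$. Then $f_0,\dots,f_p\le1$ and
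\[
f_0\le\tau+K\sum_{i=1}^p(1-f_i).
\]
\end{enumerate}
\end{proposition}

The tests will force a nearly optimal $\J$ to contain a long initial segment of $\N$, together with a computation of the digits of $\tau$. The $s$-graph $R_0$ reads these digits in a way that is very insensitive to errors in the weights.

\step{The constants.}
Fix a one-tape universal Turing machine with cells $1,2,\dots$ and with the head initially on cell $1$. One track of the tape holds a finite program. Twenty further tracks hold one mark each, in positions $n_1,\dots,n_{20}$. The machine reports an output in $\{0,\dots,2^h-1\}$ through its halting state. Put $n=\max_g n_g$. There is an absolute constant $c$, independent of $h$, such that every multitape algorithm with running time $O(n^2)$ is simulated by some program in fewer than $n^c$ steps for all large $n$.

Let $M:=80c$ and $b:=2^M$, and fix $h$ with $2^{h-1}>(4b)^{20}$. Put
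\[
\tau_0:=\tfrac12,\qquad \tau_1:=\tfrac12+2^{-h}(b-1)^{20},\qquad s:=22+20M+2h.
\]
All constants implied by $O(\cdot)$ in the rest of this subsection are independent of $\tau$, except in running times.

\step{The digits.}
Write $\tau=\frac12+2^{-h}(b-1)^{20}y$, where $y\in[0,1]$ is fast. Let $y_0=0$, and for $n\ge1$ let $y_n\in b^{-n}\mathbb Z$ be an approximation with $|y-y_n|\le b^{-n}$, computable in time $2^{o(n)}$. Define
\[
d_0(n):=b^n(y-y_n),\qquad d_{m+1}(n):=\frac{b\,d_m(n)-d_m(n+1)}{b-1}.
\]
Then $|d_m|\le3^m$. For $m\ge1$, the number $(b-1)^md_m(n)$ is an integer that can be computed from $y_n,\dots,y_{n+m}$.

Let $\mu(j):=(b-1)b^{-j-1}$ for $j\ge0$. Telescoping gives $\sum_j\mu(j)d_{m+1}(n+j)=d_m(n)$. Put
\[
W(j_1,\dots,j_{20}):=\sum_{\emptyset\ne S\subseteq[20]}(-1)^{|S|+1}\,d_{|S|}\Big(\sum_{g\in S}j_g\Big),
\]
so that $|W|\le4^{20}$. If we average over one variable $j_g$ with respect to $\mu$, then the terms $S$ and $S\cup\{g\}$ cancel in pairs, and only $d_0(0)=y$ remains. Hence, for independent $j_g$ with laws $\nu_g$, we may replace each $\nu_g$ by $\nu_g-\mu$ when computing $\E(W-y)$. This gives
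\begin{equation}\label{eq:newton}
\E W=y+O\Big(\prod_{g=1}^{20}\|\nu_g-\mu\|_1\Big).
\end{equation}
Define
\[
\Out(n_1,\dots,n_{20}):=2^{h-1}+(b-1)^{20}\,W(\lfloor\log_2n_1\rfloor,\dots,\lfloor\log_2n_{20}\rfloor),
\]
an integer between $0$ and $2^h-1$. It depends on only $O(\log n)$ places of $y$, where $n=\max_g n_g$. So there are a program and an integer $n_0$ such that the machine always outputs $\Out$, and does so in fewer than $n^c$ steps when $n>n_0$.

Let $\Tab(n_1,\dots,n_{20},t,z)$ be the content of cell $z$ at time $t\ge1$ in this computation, including the state if the head is there. Also put
\[
\cmp(u,v):=(\langle u-v\rangle,\langle u-2v\rangle),\qquad\text{where }\langle a\rangle:=\max\{-3,\min\{3,a\}\}.
\]
Both functions take values in finite sets that do not depend on $\tau$. We write these values in binary.

\step{The structure $\I$.}
Each part is a copy of $\N=\{1,2,\dots\}$, and its vertex $1$ is called a \emph{unit}. We regard $\Tab$ as a function on $V_1\times\dots\times V_{22}$, and $\cmp$ as a function on every ordered pair of distinct parts. The parts after $V_{22}$ are divided into $20$ \emph{groups} of $M$ parts and $h$ \emph{pairs}.

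Given a transversal, let $n_g$ be its least entry in group $g$. Let $Y\in\{0,\dots,2^h-1\}$ be the number whose $i$-th binary digit is the parity of the number of units in the $i$-th pair. The transversal belongs to $R_0$ if $Y<\Out(n_1,\dots,n_{20})$.

For $i\ne j$, let $\sigma_0$ be the partition $(V_i,V_j)$, and let $\sigma_1$ separate the two units from the rest of $V_i\cup V_j$. We use three kinds of tests.
\begin{enumerate}[label=(T\arabic*)]
\item For all $i\ne j$, we take the test that always uses $\sigma_0$ and the test that always uses $\sigma_1$. These are complete $s$-partite $s$-graphs.
\item For every bit of $\Tab$, and of $\cmp$ on each ordered pair of parts, fix two parts $V_i,V_j$ that are not among its arguments. The test uses $\sigma_0$ or $\sigma_1$ according to the value of this bit at $w$.
\item For all distinct $i,j,l$, we take two tests on $i,j$. Let $a$ be the vertex of $w$ in $V_l$. The partition is obtained from $\sigma_0$ by exchanging $S\subseteq V_i$ with $T\subseteq V_j$, where $(S,T)$ is
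\[
\big([a+1,2a+2),\,[2a+2,\infty)\big)\qquad\text{or}\qquad\big(\{2a\},\{2a+1\}\big),
\]
respectively.
\end{enumerate}
The number $p$ of tests does not depend on $\tau$.

\begin{proof}[Proof of Proposition~\ref{prop:engine}]
Give the vertex $n$ of each part the weight $x^*(n):=2^{-2\lfloor\log_2n\rfloor-1}$, and let $X^*(n):=\sum_{m\ge n}x^*(m)$. Then
\[
X^*(1)=1,\quad X^*(2n)=\tfrac12X^*(n),\quad x^*(2n)=x^*(2n+1),\quad x^*(n)\ge\tfrac1{2n^2},\quad X^*(n)\le\tfrac2n.
\]
Every side in every test has weight $1$, so all tests have value $1$. For a random transversal, $Y$ is uniform and each $\lfloor\log_2n_g\rfloor$ has law $\mu$. By~\eqref{eq:newton}, $R_0$ has value $\tau$. This proves (a).

We turn to (b). Below, \emph{bounded} means bounded in terms of $\tau$ only. We take $N$ so large that all the bounded substructures that we use have homomorphisms to $\I$.

\step{Step 1: all values are at most $1$.}
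Suppose that a dense subgraph of one of the $s$-graphs of $\J$ has more than $s$ vertices. In this subgraph, choose $s+1$ vertices and an edge through each pair of them. Let $Z$ be the union of these edges, and choose also an edge through each pair of $Z$.

A homomorphism maps $Z$ injectively to a pairwise covered set in a test on some $i,j$. (Recall that $R_0$ is contained in a test.) This set has at most one vertex in each part other than $V_i,V_j$. So all edges inside $Z$ use the same $w$, and they are mapped into one complete $s$-partite $s$-graph. But they cover all pairs of $s+1$ vertices, a contradiction. Thus every dense subgraph is a single edge, and $f_0,\dots,f_p\le1$.

\medskip
Let $D>0$ be any number with $D\ge\sum_{i\ge1}(1-f_i)$. It remains to show that $f_0\le\tau+O(D)$. We may assume that $D$ is smaller than a suitable absolute constant.

\step{Step 2: finding the parts and the units.}
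Let $R$ be an $s$-graph of $\J$ corresponding to a test of type (T1), and let $f\ge1-D$ be its value. Write $\xi^T:=\prod_{v\in T}\xi_v$. For an $(s-1)$-set $T$, let $\deg(T)$ be the total weight of the vertices that complete $T$ to an edge.

No $s+1$ vertices are pairwise covered in $R$. So the $(s-1)$-graph of all $T$ that lie in an edge has value at most $s$, since its dense subgraphs have at most $s$ vertices. As $\sum_T\xi^T\deg(T)=sf$, the Cauchy--Schwarz inequality gives
\[
\sum_{e\in R}\xi^e\sum_{u\in e}\deg(e\setminus\{u\})=\sum_T\xi^T\deg(T)^2\ge sf^2.
\]
Fix an edge $e_R$ for which the inner sum is at least $sf$. If $v$ completes $e_R\setminus\{u\}$, then every homomorphism puts $v$ and $u$ in the same class of the complete $s$-partite test. Hence the $s$ neighbourhoods are disjoint, and together they miss weight at most $sD$.

Call the vertices of all the edges $e_R$ \emph{anchors}. Keep only the vertices that lie in one of the neighbourhoods for every $R$ of type (T1). This changes the total weight and each $f_i$ by $O(D)$.

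The \emph{type} of a vertex of $\I$ records its part and whether it is a unit. It is determined by the classes of the vertex in the tests (T1). So, under a homomorphism defined on the anchors and on a kept vertex $v$, the types of the images of the anchors determine the type of the image of $v$. There are $O(1)$ ways to assign types to the anchors. One of them can be realized on every bounded set, since otherwise the union of $O(1)$ counterexamples would have no homomorphism at all. We have therefore assigned a type to each kept vertex so that every bounded set of kept vertices has a type-preserving homomorphism to $\I$.

From now on we use only kept vertices. Let $U_i$ be the set of those with part $i$, let $m_i$ be its weight, and let $x_i$ be the probability measure $\xi/m_i$ on $U_i$. If $s$ non-negative numbers have sum at most $s$ and product $1-O(D)$, then each of them is $1+O(\sqrt D)$. Applying this to the tests (T1), we get
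\begin{equation}\label{eq:mass}
m_i=1+O(\sqrt D),\qquad x_i(\text{units})=\tfrac12+O(\sqrt D).
\end{equation}

\step{Step 3: reading $\cmp$ and $\Tab$.}
Consider a test on $i,j$. For $w\in\prod_{l\ne i,j}U_l$, let $L(w)$ be the sum of $\xi_u\xi_v$ over the pairs that complete $w$ to an edge. By the AM-GM inequality, $\big(\frac{m_i+m_j}2\big)^2\prod_{l\ne i,j}m_l\le1$. So, for $w$ drawn from the product of the measures $x_l$,
\begin{equation}\label{eq:link}
\E_w\Big[\Big(\frac{m_i+m_j}2\Big)^2-L(w)\Big]\le O(D).
\end{equation}

Suppose that the test is of type (T2). The partitions $\sigma_0,\sigma_1$ make sense in $\J$, as they depend only on types. We say that the bit is \emph{known} to be $0$ at a tuple of arguments if some edge through this tuple has its pair $\{u,v\}$ separated by $\sigma_0$ but not by $\sigma_1$. The value $1$ is treated symmetrically. A known value is true under every type-preserving homomorphism defined on that edge; in particular, it is unique.

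If the bit is known, then all pairs counted by $L(w)$ cross one partition, and the integrand in~\eqref{eq:link} is non-negative. Otherwise they cross both partitions, and $L(w)\le\frac12+O(\sqrt D)$ by~\eqref{eq:mass}. Hence $\cmp$ and $\Tab$ are known at a random tuple with probability $1-O(D)$.

A \emph{picture} of a set of vertices is a type-preserving homomorphism to $\I$ under which all known values on that set are true. Every bounded set has a picture: add one certifying edge for each known bit, and apply Step~2.

For $a\in U_l$, let $\gamma(a)$ be the weight of the vertices $u$ in other parts for which $\cmp(u,a)$ is not known. Consider a test of type (T3). Let $S_a\subseteq U_i$ and $T_a\subseteq U_j$ consist of the vertices whose known comparison with $a$ places them in $S$ and $T$. Put $Z_a:=\xi(S_a)-\xi(T_a)$. Pictures show that, for every $w$ containing $a$,
\[
L(w)\le(m_i-Z_a)(m_j+Z_a)+O(\gamma(a))
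=\Big(\frac{m_i+m_j}2\Big)^2-\Big(Z_a+\frac{m_j-m_i}2\Big)^2+O(\gamma(a)).
\]
Define $\beta(a):=\gamma(a)+\sum\big(x_i(S_a)-x_j(T_a)\big)^2$, where the sum is over all tests (T3) with third index $l$. By~\eqref{eq:mass} and~\eqref{eq:link},
\begin{equation}\label{eq:beta}
\E_{a\sim x_l}\,\beta(a)=O(D).
\end{equation}

\step{Step 4: finding an initial segment of $\N$.}
A \emph{chain of length $n$} consists of vertices $a^i_m\in U_i$, for $m\in[n]$ and $i\in[s]$, with the following properties. The vertices $a^i_1$ are units. For $m<m'$ and $i\ne j$, the value $\cmp(a^j_{m'},a^i_m)$ is known, and for $m'=m+1$ it says that the difference is $1$. The vertices with a given $m$ form \emph{layer} $m$.

Whenever we put a layer into a picture, we also include the adjacent layers. Then all vertices of the layer have the same numerical image, and consecutive layers have consecutive images. So we usually omit the superscript. Induction on $m'$ shows that the known comparisons say $a_{m'}>a_m$ for $m'>m$. Induction on $m$, using a picture of the layers $m-1,m,2m-2,2m-1,2m$, shows that they say $a_{2m}=2a_m$ for $2m\le n$.

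Call $u\in U_j$ \emph{regular} if $\cmp(u,a^i_m)$ is known for all $m\le n$ and $i\ne j$. For such $u$, pictures of a few consecutive layers show that the truth of ``$u\ge a_m+e$'', for $0\le e\le3$, depends only on $m+e$ and is monotone in it. Thus there is a number $\val(u)\in[n+3]$ such that this statement holds exactly when $\val(u)\ge m+e$. Similarly, if $2m\le n+1$ and $0\le e\le2$, then ``$u\ge2a_m+e$'' holds exactly when $\val(u)\ge2m+e$. Here we use $2a_m=a_{2m-2}+2$ for $m\ge2$, and $a_1=1$ for $m=1$.

Put $\ell:=\lfloor D^{-1/20}\rfloor$. We construct a chain of length $\ell$ with $\beta(a^i_m)=O(m^2D)$. The first layer exists by~\eqref{eq:mass} and~\eqref{eq:beta}. Suppose that we have $n\le\ell$ layers. The irregular vertices have weight $O(\ell^3D)$. Let $X_j(t)$ be the $x_j$-measure of the regular vertices with $\val\ge t$. For $i\ne j$ and $2m\le n+1$, apply the bound on $\beta$ to a vertex of layer $m$ in a third part. This gives
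\begin{align*}
X_i(2m+2)+X_j(2m+2)&=X_i(m+1)\pm\eta,\\
X_i(2m+1)+X_j(2m+1)&=X_i(2m)+X_j(2m+2)\pm\eta,
\end{align*}
where $\eta=O(\ell\sqrt D)=O(\ell^{-9})$. The function $X^*$ satisfies these equations exactly.

Let $\epsilon(t):=\max_j|X_j(t)-X^*(t)|$. By~\eqref{eq:mass} we may assume that $\epsilon(1),\epsilon(2)\le\eta$. Three numbers are determined by their pairwise sums, so
\[
\epsilon(2m+2)\le\tfrac32\big(\epsilon(m+1)+\eta\big),\qquad
\epsilon(2m+1)\le\tfrac32\big(\epsilon(2m)+\epsilon(2m+2)+\eta\big).
\]
Induction gives $\epsilon(t)\le t^4\eta/9$ for even $t$ and $\epsilon(t)\le t^4\eta$ for odd $t$. Hence
\begin{equation}\label{eq:tails}
\epsilon(t)=O(\ell^{-5})\qquad\text{for all }t\le n+2.
\end{equation}
In particular, for $t\le n+1$, the vertices with $\val=t$ have measure at least $1/(4t^2)$ in each part. If $n<\ell$, choose $a^j_{n+1}$ among those with $\val=n+1$ so as to minimize $\beta$. By~\eqref{eq:beta}, this extends the chain as required.

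From now on, $\val$ refers to the chain of length $\ell$. By~\eqref{eq:tails}, its law in each part is within $O(1/\ell)$ of $x^*$ in total variation.

\step{Step 5: verifying the computation.}
Put $\ell':=\lfloor D^{-1/70}\rfloor$. For $n\le\ell'$ and $i\le22$, choose $\tilde a^i_n$ independently according to $x_i$ conditioned on $\val=n$. The probability that $\Tab$ is unknown at some tuple of these vertices is at most $\ell'^{\,22}(4\ell'^{\,2})^{22}\,O(D)<1$. Fix a choice for which it is known at all of them.

We claim that, for $n_1,\dots,n_{20}\le\ell'$ and $t+z\le\ell'$, the known value satisfies
\begin{equation}\label{eq:tab}
\Tab(\tilde a^1_{n_1},\dots,\tilde a^{20}_{n_{20}},\tilde a^{21}_t,\tilde a^{22}_z)=\Tab(n_1,\dots,n_{20},t,z).
\end{equation}
In a picture containing layer $n$, the vertex $\tilde a^i_n$ has the same image as that layer. For $t=1$, the content of cell $z$ depends only on which $n_g$ equal $z$, and on the position of $z$ relative to the program. A picture of the layers $z,n_1,\dots,n_{20}$ and of boundedly many initial layers preserves this information. For $t>1$, the content is a fixed function of the contents of cell $z$ and its neighbours at time $t-1$. A picture of the relevant layers gives the induction step. This proves~\eqref{eq:tab}.

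\step{Step 6: bounding $f_0$.}
Put $\ell'':=\lfloor D^{-1/M}\rfloor$, and note that $2\ell''^{\,c}\le\ell'$. Choose a random transversal of $U_1,\dots,U_s$. We say that group $g$ \emph{shows} $n$ if the comparisons of its $M$ vertices with $a^g_n$ are known and say that their minimum equals $a^g_n$. A group shows at most one number.

Suppose that group $g$ shows no $n\le\ell''$. One possibility is that all its vertices are known to exceed $a^g_{\ell''}$. Otherwise, consider the first $n$ for which they are not all known to exceed $a^g_n$. Then some comparison with $a^g_n$ is unknown, while all the vertices are known to exceed $a^g_{n-1}$ (if $n>1$). By~\eqref{eq:tails} and the bound on $\beta(a^g_n)$, these two events have total probability at most
\[
O(\ell''^{\,-M})+\sum_{n\le\ell''}O(n^2D)\,O(n^{-(M-1)})=O(D).
\]
Let $n_g$ be the number up to $\ell''$ shown by group $g$, and put $n_g=1$ if there is none. With probability $1-O(1/\ell)$, the number $n_g$ is the minimum of $\val$ over the group. So the law of $\lfloor\log_2n_g\rfloor$ is within $O(D^{1/20})$ of $\mu$, and~\eqref{eq:newton} gives $\E\Out(n_1,\dots,n_{20})=2^h\tau+O(D)$.

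The number $Y$ depends only on types and is independent of the $n_g$. Each of its digits is the sum modulo $2$ of two independent bits of bias $O(\sqrt D)$. So the law of $Y$ is within $O(D)$ of the uniform law. Therefore
\[
\mathbb P\big(Y<\Out(n_1,\dots,n_{20})\big)=\tau+O(D).
\]

Finally, suppose that the transversal is an edge of $R_0$ and that every group shows a number up to $\ell''$. We claim that $Y<\Out(n_1,\dots,n_{20})$. If $\max_g n_g\le n_0$, take a picture of the edge together with all layers up to $\max_g n_g$. The group minima in this picture are exactly the $n_g$, and the claim follows.

Otherwise the machine, on input $(n_g)$, is in its halting state in some cell $z$ at some time $t$, where $t+z\le2\ell''^{\,c}\le\ell'$. Take a picture of the edge, the layers $n_g$, and the $22$ vertices in~\eqref{eq:tab}. In this picture, the machine run on the group minima reaches the same halting state. So it has the same output, and the claim follows again.

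As $\prod_i m_i\le1$, we conclude that $f_0\le\tau+O(D)$.
\end{proof}

\subsection{From structures to one forbidden hypergraph}\label{sec:frames}

An $r$-uniform \emph{frame} consists of a finite set $O$, families $\mathcal C_0,\mathcal C_1,\mathcal C$ of subsets of $O$ of sizes $r$, $r-1$ and $r-s$ respectively, and a label $i(C)\in\{0,\dots,p\}$ for each $C\in\mathcal C$. Given a structure $\J$, the frame defines an $r$-graph $G[\J]$ on the disjoint union $O\cup V(\J)$. Its edges are
\begin{itemize}
\item the members of $\mathcal C_0$,
\item the sets $C\cup\{v\}$ with $C\in\mathcal C_1$ and $v\in V(\J)$, and
\item the sets $C\cup e$ with $C\in\mathcal C$ and $e\in R_{i(C)}$.
\end{itemize}
Vertices in $O$ are \emph{outer} and the others are \emph{inner}. The frame is \emph{coded} if $r>s$, $\mathcal C_0=\mathcal C_1=\emptyset$, and $|C\setminus C'|\ge3$ for all distinct $C,C'\in\mathcal C$.

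Let $\I$ be standard. We call $G[\I]$ \emph{tight} if there is $N$ such that $\lambda(G[\J])\le\lambda(G[\I])$ for every $\J$ that is $N$-locally $\I$. The next lemma is a bounded search argument, similar in spirit to one in~\cite[Section~2]{XY}.

\begin{lemma}\label{lem:local}
If $G=G[\I]$ is tight, then there is $N'$ such that every dense $H$ with $\lambda(H)>\lambda(G)$ has a set $X$ of at most $N'$ vertices with $H[X]\not\to G$.
\end{lemma}
\begin{proof}
Let $N\ge r$ witness tightness. Consider a partial injection $\sigma$ from $V(H)$ to $O$. Call it \emph{good} if, for every set $Z$ of at most $N$ vertices outside its domain, $\sigma$ extends to a homomorphism $H[Z\cup\operatorname{dom}\sigma]\to G$ that takes $Z$ to inner vertices.

Suppose that $\sigma$ is good. Define $\J$ on $V(H)\setminus\operatorname{dom}\sigma$ by putting $e$ into $R_i$ whenever $e\cup\sigma^{-1}(C)\in H$ for some $C\in\mathcal C$ with label $i$. Then $\J$ is $N$-locally $\I$ and $H\to G[\J]$. This contradicts $\lambda(H)>\lambda(G)$. So no $\sigma$ is good.

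Put $X_0=\emptyset$. Obtain $X_{j+1}$ from $X_j$ by adding, for each partial injection from $X_j$ to $O$, a set $Z$ which shows that it is not good. Let $X$ consist of $X_{|O|+1}$ and an edge through each of its pairs. The size of $X$ is bounded independently of $H$.

A homomorphism $H[X]\to G$ would be injective on $X_{|O|+1}$. So, for some $j\le|O|$, it would map no vertex of $X_{j+1}\setminus X_j$ to $O$. Let $\sigma$ be its restriction to the vertices of $X_j$ with outer image. The set $Z$ added for $\sigma$ now gives a contradiction.
\end{proof}

\begin{lemma}\label{lem:settled}
Let $A=A[\I]$ come from a coded $k$-uniform frame and a standard structure. Let $H$ be a $k$-graph and $n\ge k$. Suppose that $g:V(H)\times[n]\to V(A)$ maps $\{(u,\iota(u)):u\in e\}$ onto an edge for every $e\in H$ and every injection $\iota:e\to[n]$. Call $u$ \emph{settled} if $g(u,\cdot)$ is a constant outer vertex or takes only inner values.

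If all non-isolated vertices of $H$ are settled, then $H\to A$. This hypothesis always holds when $n>k$.
\end{lemma}
\begin{proof}
Let $n>k$, $u\in e\in H$ and $a\ne a'$ in $[n]$. Choose distinct indices other than $a,a'$ for the remaining vertices of $e$. We obtain two edges of $A$ that differ only in the vertices $g(u,a)$ and $g(u,a')$. Their outer parts coincide because the frame is coded. So these two vertices are equal or both inner. This proves the last statement.

For the first statement, define $\psi(u):=g(u,1)$ if this vertex is outer. If $g(u,1)\in V_l$, define $\psi(u):=g(u,l)$. Fix $e\in H$. Its images have a common outer part $C$. The other $s$ vertices of $e$ are mapped onto an edge of $R:=R_{i(C)}$ whenever they receive distinct indices.

Suppose that every edge of $R$ meets $V_l$ exactly once. Since $n>s$, we can change the index of one vertex while keeping the others fixed. So, for each of these $s$ vertices $u$, the truth of $g(u,a)\in V_l$ does not depend on $a$. If $R=R_0$, this applies to all $l$. Then $\psi$ uses $s$ distinct indices, and $\psi(e)$ is an edge.

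If $R$ is a test on $i,j$, it applies to all $l\ne i,j$. Then $\psi$ maps $s-2$ of the vertices to a transversal $w$, using the indices in $[s]\setminus\{i,j\}$. Let $u,u'$ be the other two. For distinct $a,a'\in\{i,j,s+1\}$, the vertices $g(u,a)$ and $g(u',a')$ lie on opposite sides of the partition chosen for $w$. It follows that the side of $g(u,a)$ does not depend on $a\in\{i,j,s+1\}$, and likewise for $u'$. Since $\psi$ uses index $i$ or $j$ at $u$ and $u'$, the set $\psi(e)$ is an edge.
\end{proof}

\begin{lemma}\label{lem:coded}
If a tight $r$-graph $G$ comes from a coded frame and $\lambda(G)<1$, then $\lambda(G)\in\Pi^{(r)}_1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:local}, there are connected $r$-graphs $H_1,\dots,H_n$, each with an edge and with $H_i\not\to G$, such that every dense $H$ with $\lambda(H)>\lambda(G)$ contains one of them. By Lemma~\ref{lem:turan}, it suffices to show that $F:=H_1\times\dots\times H_n$ has no homomorphism to $G$. Suppose that $f$ is one.

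Choose edges $e_i\in H_i$. Any two edges of $e_1\times\dots\times e_n$ are linked by a sequence of steps, each of which replaces two vertices. As the frame is coded, all their images have the same outer part $C$. For $o\in C$, the preimage of $o$ meets each edge of this product exactly once. So it is independent in the sense of Theorem~\ref{thm:GL} and has density $1/r$. Thus all these preimages are obtained by fixing one and the same coordinate, say the first.

Identify each of $e_2,\dots,e_n$ with $[r]$, and put $g(u,a):=f(u,a,\dots,a)$ for $u\in V(H_1)$. All vertices of $e_1$ are settled. For any $e\in H_1$, apply the argument of the previous paragraph to $g$ on $e\times[r]$. If it selects the first coordinate, then all vertices of $e$ are settled. If it selects the second, then none is. Since $H_1$ is connected, all its vertices are settled. Lemma~\ref{lem:settled} gives $H_1\to G$, a contradiction.
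\end{proof}

\subsection{Small densities}

\begin{proposition}\label{prop:A}
There is an integer $k>s$ such that, for every fast $t\in[1,2]$, some tight $k$-graph $A$ with a coded frame has $\kappa(A)=t$.
\end{proposition}
\begin{proof}
For integers $q\ge3$ and $L\ge2$, and for $f\in[0,1]^L$, define
\[
\Psi(f):=\max\Big\{\sum_{j=1}^Lf_jw_j:\ y_a\ge0,\ \sum_{a=1}^Ly_a=L-1\Big\},
\qquad\text{where }w_j:=\prod_{a\ne j}y_a^q.
\]
Equal $y_a$ give $\Psi(f)\ge e^{-q}\sum_j f_j$. We claim that, for every $\varepsilon>0$ and all $q$ large in terms of $\varepsilon$,
\begin{equation}\label{eq:spread}
\text{if }\Psi(f)>1,\text{ then every maximizer has }w_j=(1\pm\varepsilon)e^{-q}\text{ for all }j.
\end{equation}
Indeed, the numbers $\nu_j:=f_jw_j/\Psi(f)$ sum to $1$, and the Lagrange conditions give $y_a=1-\nu_a$. Hence, for every $j$,
\[
\nu_j<w_j=\prod_{a\ne j}(1-\nu_a)^q\le e^{-q(1-\nu_j)}.
\]
The concave function $\ln\nu+q(1-\nu)$ vanishes at $1$ and is positive at $2e^{-q}$. So $\nu_j<2e^{-q}$ for all $j$. It follows that $\ln w_j=-q+O(qe^{-q})$, which proves~\eqref{eq:spread}.

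Put $\rho:=(\tau_0+2Kp)/(\tau_1+2Kp)<1$. Fix $\varepsilon\le1/3$ with $(1+\varepsilon)(\rho+\varepsilon)\le1$. Fix $q$ so that~\eqref{eq:spread} holds and $e^{-q}(1+2Kp)\le\varepsilon$. Given $t$, let
\[
n:=\Big\lceil\frac{te^q}{\tau_1+2Kp}\Big\rceil,\qquad L:=n(1+2Kp).
\]
Take $O=[L]\times[q]$ and $\mathcal C=\{C_1,\dots,C_L\}$, where $C_j:=O\setminus(\{j\}\times[q])$. Give label $0$ to $n$ of these sets, and give each of the labels $1,\dots,p$ to $2Kn$ of them. This is a coded frame. By the AM-GM inequality, $\kappa(A[\J])$ is the supremum of $\Psi(f)$ over the weightings of $\J$ of total weight $s$, where $f_j$ is the value of $R_{i(C_j)}$.

Let $f^\tau$ have entry $\tau$ at label $0$ and entry $1$ elsewhere. Then $\Psi(f^{\tau_1})\ge t$, while~\eqref{eq:spread} gives
\[
\Psi(f^{\tau_0})\le\max\{1,(1+\varepsilon)(\rho t+\varepsilon)\}\le t.
\]
By Lemma~\ref{lem:fast}, there is a fast $\tau\in[\tau_0,\tau_1]$ with $\Psi(f^\tau)=t$. Take $\I$ and $N$ from Proposition~\ref{prop:engine}. Part (a) gives $\kappa(A[\I])\ge t$.

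Now let $f$ come from a structure that is $N$-locally $\I$. By part (b), $f\in[0,1]^L$. Suppose that $\Psi(f)>1$, and let $D$ be the sum of the deficits from $1$ of the $p$ tests. At a maximizer we have $\max_j w_j\le2\min_j w_j$, so
\[
\sum_jw_j(f_j-f^\tau_j)\le nKD\max_j w_j-2nKD\min_j w_j\le0.
\]
Thus $\Psi(f)\le t$ in all cases. This applies in particular to the finite substructures of $\I$. So $A[\I]$ is tight and $\kappa(A[\I])=t$.

Its uniformity $q(L-1)+s$ is bounded by an absolute constant $k$. We make it exactly $k$ by adding common outer vertices to all edges, which preserves $\kappa$ by~\eqref{eq:join}.
\end{proof}

From now on, $r$ is sufficiently large in terms of $k$. The proof of the next proposition uses an edge-deletion argument that also appears in~\cite{GRS}.

\begin{proposition}\label{prop:small}
Every fast $\alpha\in[\theta_r,r^{-5}]$ belongs to $\Pi^{(r)}_1$.
\end{proposition}
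\begin{proof}
Choose a prime $q\in[r^2,2r^2]$. Following Graham and Sloane~\cite{GS}, colour each $(r-k)$-subset $e$ of $\mathbb F_q$ by the pair $\big(\sum_{v\in e}v,\sum_{v\in e}v^2\big)$. These two sums determine a set of given size at most $2$. So distinct sets $e,e'$ of the same colour have $|e\setminus e'|\ge3$.

A largest colour class $B^*$ has $\lambda(B^*)\ge1/(2q^2)$. Since $\theta_{j+1}/\theta_j\ge1/e$ for all $j$, we get $\theta_r\kappa(B^*)\ge e^{-k}/(8r^4)\ge\alpha$.

Delete the edges of $B^*$ one at a time until a single edge remains. Each deletion lowers $\kappa$ by at most $1$, and hence by a factor of at most $2$. So we meet a subgraph $B$ for which $t:=\alpha/(\theta_r\kappa(B))$ lies in $[1,2]$. The number $t$ is fast.

Take $A$ from Proposition~\ref{prop:A}. Then $A*B$ comes from a coded frame, in which the vertices of $B$ are outer. By~\eqref{eq:join}, it is tight and has Lagrangian $\alpha$. Now apply Lemma~\ref{lem:coded}.
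\end{proof}

\subsection{Large densities}

The following proposition completes the proof of Theorem~\ref{thm:main}. Here we attach $A$ to a subgraph of a large clique, and the role of the code is played by the pairs with large links.

\begin{proposition}\label{prop:large}
Every fast $\alpha\in(r^{-5},1)$ belongs to $\Pi^{(r)}_1$.
\end{proposition}
\begin{proof}
Let $K^r_m$ be the complete $r$-graph on $[m]$, and let $\Lambda_m:=\lambda(K^r_m)=\prod_{i<r}(1-i/m)$. We have
\begin{equation}\label{eq:Lambda}
\Lambda_m\le\exp\Big(-\tbinom r2/m\Big),\qquad\Lambda_{m-1}\ge\exp\Big(-\tbinom r2/(m-r)\Big).
\end{equation}
Let $m\ge r$ be the least integer with $\alpha\le\Lambda_m+(m+1)^{-r/8}$. Since $\alpha>r^{-5}$, we have $m>r^{3/2}$. Put
\[
c:=\begin{cases}r&\text{if }\alpha\le\Lambda_m,\\ \lceil m^{9/10}\rceil&\text{if }\alpha>\Lambda_m,\end{cases}
\qquad\qquad\delta:=4^r(10c/m)^{2r/5}.
\]
Then $r\le c\le m/10$, and we claim that
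\begin{equation}\label{eq:margin}
\alpha\ge\Lambda_{m-1}+\delta.
\end{equation}
In the first case $c/m\le m^{-1/3}$. So $\delta\le m^{-r/8}$, and~\eqref{eq:margin} follows from the minimality of $m$. In the second case $\Lambda_m\ge r^{-5}/2$. Therefore $\Lambda_m-\Lambda_{m-1}\ge\Lambda_m/m^2\ge m^{-6}\ge\delta$.

\step{Step 1: the construction.}
Given an $r$-graph $B$ on $[m]$ and a $k$-graph $A$, define $G$ as follows. Replace vertex $1$ of $B$ by the set $V(A)$, so that each edge through $1$ gives one edge through each vertex of $A$. Then add all sets $S\cup e$, where $e\in A$ and $S$ is an $(r-k)$-subset of $\{2,\dots,c\}$. If $\kappa(A)=t$, then $\lambda(G)$ equals
\[
\varphi_B(t):=r!\max_x\Big(P_B(x)+t\,(x_1/k)^k\sum_S\prod_{i\in S}x_i\Big),
\]
where $x$ ranges over the weightings of $[m]$ of total weight $1$.

By~\eqref{eq:join} and~\eqref{eq:Lambda}, we have $\varphi_\emptyset(1)\le\lambda(K^{r-k}_{c-1})\le\Lambda_{m-1}\le\alpha$. Also $\varphi_{K^r_m}(1)\ge\alpha$. This is clear in the first case. In the second case, the uniform weighting gives
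\[
\varphi_{K^r_m}(1)\ge\Lambda_m+k^{-k}(c/2)^{r-k}m^{-r}\ge\Lambda_m+m^{-r/8}.
\]

Add the edges of $K^r_m$ one by one in colexicographic order. Let $B'=B\cup\{e\}$ be one step of this process. The $r$-graph $B'$ is left-compressed. So, if $i<j$ and $x_i<x_j$, exchanging $x_i$ and $x_j$ decreases neither term in the definition of $\varphi_{B'}(1)$. Hence there is a maximizer with $x_1\ge\dots\ge x_m$. Using only the sets $S\subseteq\{2,\dots,r\}$, we see that it satisfies
\[
(x_1/k)^k\sum_S\prod_{i\in S}x_i\ge k^{-k}\binom{r-1}{k-1}x_1\cdots x_r\ge\prod_{i\in e}x_i.
\]
Thus $\varphi_B(2)\ge\varphi_{B'}(1)$. It follows that some $B$ satisfies $\varphi_B(1)\le\alpha\le\varphi_B(2)$.

By Lemma~\ref{lem:fast}, $\varphi_B(t)=\alpha$ for a fast $t\in[1,2]$. Take $A$ from Proposition~\ref{prop:A}. The resulting $G$ comes from a frame and has $\lambda(G)=\alpha$. It is tight because $\varphi_B$ is non-decreasing.

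\step{Step 2: rich pairs.}
Put $a:=\lfloor r/10\rfloor$ and $d:=\lceil2c/a\rceil$. Call a pair $\{u,v\}$ in an $r$-graph \emph{rich} if there are disjoint $a$-sets $T_1,\dots,T_d$, avoiding $u$ and $v$, such that each $T_i\cup\{u,v\}$ lies in an edge and $T_1\cup\dots\cup T_d$ is pairwise covered. Homomorphisms preserve rich pairs. A pair in a product is rich if all its projections are.

No pair inside $V(A)$ is rich in $G$. Otherwise each $T_i$ would have at least $a-k$ vertices in $\{2,\dots,c\}$, whereas $d(a-k)\ge c$.

We claim that every dense $H$ with $\lambda(H)>\alpha$ has an $m$-set $Q$ that contains an edge and in which all pairs are rich. Let $x$ be an optimal weighting of total weight $1$, and sample $r$ vertices independently according to $x$. Put $r_1=\lfloor r/2\rfloor$ and $r_2=\lceil r/2\rceil$. If the sample is an edge, then the first $r_1$ vertices are distinct and the last $r_2$ avoid them. Since $r_2x_v\le1$, we get
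\[
\Lambda_{m-1}<\lambda(H)\le\Big(\sum_vx_ve^{-r_2x_v}\Big)^{r_1}\le\exp\Big(-\frac{r_1r_2}2\sum_vx_v^2\Big).
\]
By~\eqref{eq:Lambda}, $\sum_v x_v^2\le4/(m-r)\le5/m$.

Suppose that $\{u,v\}$ is not rich. Take a maximal family of disjoint $a$-sets $T$ that avoid $u,v$ and for which $T\cup\{u,v\}$ lies in an edge. As $H$ covers all pairs, the family has fewer than $d$ members. So its union $Z$ has fewer than $2c$ vertices, and $x(Z)\le\sqrt{10c/m}$ by the Cauchy--Schwarz inequality. Every edge through $u,v$ has fewer than $a$ further vertices outside $Z$. Hence the probability that the sample is an edge containing a non-rich pair is at most
\[
\binom r2\binom{r-2}{a-1}(10c/m)^{(r-1-a)/2}\le\delta.
\]
Delete all such edges. By~\eqref{eq:margin}, the Lagrangian is still greater than $\Lambda_{m-1}$. A dense subgraph with this Lagrangian has at least $m$ vertices, and all its pairs are rich in $H$. This proves the claim.

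\step{Step 3: the forbidden $r$-graph.}
For each dense $H$ with $\lambda(H)>\alpha$, choose $Q$ as above. By Lemma~\ref{lem:local}, choose a set $X\supseteq Q$ of bounded size with $H[X]\not\to G$. Form a subgraph of bounded size from $H[X]$, an edge through each pair of $X$, and the edges that witness the richness of the pairs in $Q$.

Up to isomorphism, this gives finitely many triples $(H_i,X_i,Q_i)$, $i\in[n]$. Let $F:=H_1\times\dots\times H_n$. By Lemma~\ref{lem:turan}, it remains to show that $F\not\to G$. Suppose that $f:F\to G$ is a homomorphism.

Colour each vertex $j\in\{2,\dots,m\}$ of $G$ by $j$, and colour $V(A)$ by $1$. Rich pairs receive distinct colours. So $f$ induces a proper $m$-colouring of $Q_1\times\dots\times Q_n$, viewed as the graph in Theorem~\ref{thm:GL}. This colouring depends on one coordinate only, say the first. Identify $Q_1$ with $[m]$ so that the colour of $(j,y)$ is $j$ for all $y\in Q_2\times\dots\times Q_n$.

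Put $U:=X_1\setminus\{2,\dots,m\}$. Let $u\in U$, $j\in\{2,\dots,m\}$ and $y\in Q_2\times\dots\times Q_n$. If $y'$ differs from $y$ in every coordinate, then the pair $(u,y),(j,y')$ is covered in $F$. So $f(u,y)\ne j$. As $j$ was arbitrary, $f(u,y)\in V(A)$.

For $i\ge2$, identify an edge inside $Q_i$ with $[r]$, and put $g(u,l):=f(u,l,\dots,l)$ for $u\in X_1$ and $l\in[r]$. Then $g(j,\cdot)=j$ for $2\le j\le m$, and $g(u,\cdot)$ takes values in $V(A)$ for $u\in U$. So every edge $e$ of $H_1[X_1]$ has $0$, $1$ or $k$ vertices in $U$.

In the first two cases, $e$ is mapped onto an edge of $G$ by every map that fixes $2,\dots,m$ and sends $U$ into $V(A)$. In the last case, $e\setminus U\subseteq\{2,\dots,c\}$. Moreover, the $k$-graph formed by these sets $e\cap U$ satisfies the assumptions of Lemma~\ref{lem:settled} with $n=r>k$. It therefore has a homomorphism to $A$. Extending this homomorphism by the identity on $\{2,\dots,m\}$ gives $H_1[X_1]\to G$, a contradiction.
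\end{proof}

\section{Concluding remarks}

The constant $r_0$ given by our proof is enormous, and Problem~\ref{prob} is not settled here for smaller uniformities. As noted in the introduction, Theorem~\ref{thm:main} is false for $r=3$.

\begin{problem}
What is the least $r_0$ for which Theorem~\ref{thm:main} holds?
\end{problem}

Some assumption on $\alpha$ is needed in Theorem~\ref{thm:main}, since $\Pi^{(r)}_1$ is countable. We do not claim that all its elements are fast, so the theorem does not describe the whole set. It does show that, for $r\ge r_0$, the sets $\Pi^{(r)}_1$, $\Pi^{(r)}_{\rm fin}$ and $\Pi^{(r)}_\infty$ contain the same fast numbers below $1$. This suggests the following question.

\begin{problem}
Is $\Pi^{(r)}_1=\Pi^{(r)}_{\rm fin}\setminus\{1\}$ for every sufficiently large $r$?
\end{problem}

\end{document}
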